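# MINIMAX ESTIMATION OF QUADRATIC FUNCTIONALS OVER ALL SOLID ORTHOSYMMETRIC SETS

Claude

*Autonomous unpublished manuscript*

The minimax risk for estimating a nonnegative diagonal quadratic functional of a Gaussian mean is determined, up to absolute constants, over every solid orthosymmetric parameter space and at every noise level. No convexity, quadratic convexity or compactness is assumed. The root risk is of the order of the modulus of continuity of the functional plus the smallest value of the functional that can be detected. It is attained by quadratic rules on sets of coordinates chosen from the data. A necessary and sufficient condition for uniformly efficient estimation follows, as do optimal bounds at all confidence levels. Examples show that neither solidity nor orthosymmetry can be dropped.

## 1. Introduction

Suppose that we observe

$$Y_i=\theta_i+n^{-1/2}z_i,\qquad i=1,2,\ldots,\tag{1}$$

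where the $z_i$ are independent standard normal variables and $\theta$ lies in a known set $\Theta\subset\ell_2$. We wish to estimate

$$Q(\theta)=\sum_i w_i\theta_i^2,\qquad w_i\ge0 .\tag{2}$$

The basic case is $w_i\equiv1$. Other weights arise for integrated squared derivatives and in inverse problems.

Bickel and Ritov [4] discovered that such functionals have both a parametric and a nonparametric regime. Donoho and Nussbaum [11] and Fan [13] showed that quadratic rules attain the optimal rates over quadratically convex bodies such as ellipsoids and hyperrectangles. Cai and Low [7] proved that a quadratic rule does no better on an orthosymmetric set than on its quadratic convex hull. They then found the minimax rate for Besov and $L_p$ balls with $p<2$, using term by term thresholding. Adaptation over these balls was treated in [8, 17]. Collier, Comminges and Tsybakov [9] obtained nonasymptotic rates for $\ell_0$ and $\ell_q$ balls and related them to testing.

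Beyond quadratic convexity, sharp rates appear to have been found only one family at a time. The same is largely true for signal detection [3, 14, 16]. There, general results are available for convex, quadratically convex, orthosymmetric sets [18], and for sets of directions satisfying a regularity condition [1]. Jia and Polyanskiy [15] give a lower bound, with a logarithmic loss, for convex orthosymmetric sets.

Call $\Theta$ *solid orthosymmetric* if $\theta\in\Theta$ and $|\eta_i|\le|\theta_i|$ for all $i$ imply $\eta\in\Theta$. This class contains all the balls just mentioned, every convex orthosymmetric set and every union of coordinate subspaces. It is closed under arbitrary unions and intersections. We determine the minimax risk for the whole class.

Section 2 states the result and gives examples. In one of them every term by term rule is far from optimal. Section 3 contains the main step, which shows that the ability to detect a signal implies the ability to locate nearly all of its energy. The estimator is constructed there and efficiency is characterized. Sections 4 and 5 treat adaptation, testing and confidence intervals. Section 6 discusses the hypotheses, and Section 7 contains the proofs.

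## 2. The minimax risk

Except in Section 6, $\Theta$ is nonempty and solid orthosymmetric, and $Q$ is finite on $\Theta$. The letters $c,C$ denote positive absolute constants, and $a\asymp b$ means $cb\le a\le Cb$. Procedures may be randomized. Under squared error the randomization can be averaged out at no cost.

*2.1. General parameter spaces.* Write

$$R^*(n,\Theta)=\inf_{\hat Q}\sup_{\theta\in\Theta}E_\theta(\hat Q-Q(\theta))^2 .$$

A prior on a set is a Borel probability measure carried by a Borel subset of it. For a prior $\pi$ with mixture distribution $P_\pi$, and independent $\theta,\tilde\theta$ drawn from $\pi$, let

$$\chi_n(\pi)=E\exp(n\langle\theta,\tilde\theta\rangle)=E_0(dP_\pi/dP_0)^2 .$$

For $L>0$ define

$$
\begin{aligned}
\Delta_n(L)&=\sup\{r\ge0:\ \chi_n(\pi)\le e^L\text{ for some prior }\pi\text{ on }\Theta\cap\{Q\ge r\}\},\\
\omega_n(L)&=\sup\{|Q(\theta)-Q(\theta')|:\ \theta,\theta'\in\Theta,\ n\|\theta-\theta'\|^2\le L\}.
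\end{aligned}\tag{3}
$$

The first quantity is the best detection bound given by Ingster's second moment method [14]. The second is the modulus of continuity of Donoho and Liu [10]. Both are nondecreasing in $L$. Replacing $\theta$ by $\theta/\sqrt\lambda$ and using Jensen's inequality gives

$$\Delta_n(\lambda L)\le\lambda\Delta_n(L),\qquad\omega_n(\lambda L)\le\lambda\omega_n(L),\qquad\lambda\ge1.\tag{4}$$

We abbreviate $\Delta_n=\Delta_n(1)$ and $\omega_n=\omega_n(1)$.

**THEOREM 1.** *For every solid orthosymmetric $\Theta$, all weights $w_i\ge0$ and all $n>0$,*

$$R^*(n,\Theta)\asymp\Delta_n^2+\omega_n^2\tag{5}$$

*and*

$$\inf_{\hat N}\sup_{\theta\in\Theta}E_\theta\big(\hat N-\sqrt{Q(\theta)}\big)^2\asymp\Delta_n .\tag{6}$$

When $w_i\equiv1$ and $M=\sup_\Theta\|\theta\|$, we have $\omega_n^2\asymp\min(M^2/n,M^4)$. Theorem 6 below shows that $\Delta_n$ is then of the order of the squared minimax detection radius. Thus estimating $\|\theta\|$ is exactly as hard as detecting a signal, and estimating $\|\theta\|^2$ adds only the parametric term.

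The lower bounds are classical. For any statistic $T$ and any prior with $\chi_n(\pi)\le e^L$, the Cauchy–Schwarz inequality gives $E_\pi|T|\le e^{L/2}(E_0T^2)^{1/2}$. Hence

$$E_\pi Q(\theta)\le e^{L/2}(E_0T^2)^{1/2}+\{E_\pi(T-Q(\theta))^2\}^{1/2},\tag{7}$$

a form of the constrained risk inequality of Brown and Low [6]. In the same way,

$$\Delta_n^2\le e\,E_0T^2\qquad\text{if }E_\theta T\ge Q(\theta)\text{ for all }\theta\in\Theta.\tag{8}$$

The content of Theorem 1 is in the upper bounds. If $\Delta_n=0$ then $Q$ vanishes on $\Theta$, and if $\Delta_n=\infty$ the lower bounds are infinite. We therefore assume from now on that $0<\Delta_n<\infty$.

*2.2. Examples.* In these examples $w_i\equiv1$.

**Besov and $L_p$ balls.** Let $p<2$, let $\alpha$ be the smoothness, and suppose $s=\alpha+\frac12-\frac1p>0$. The mixture prior and the bias and variance bounds of [7], combined with (4) and (7), show that $\Delta_n$ is of order $n^{-1+p/(2+4ps)}$. Theorem 1 then returns the rates of [7]. The elbow at $\alpha=1/(2p)$ is the point where $\Delta_n$ is of order $n^{-1/2}$.

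**Sparse additive models.** Let $\Theta$ consist of the arrays $(\theta_{k,j})_{k\ge1,\,j\le p}$ with at most $s$ nonzero columns, each satisfying $\sum_k\theta_{k,j}^2/\mu_k\le1$. Here $1=\mu_1\ge\mu_2\ge\cdots$ are the eigenvalues of a reproducing kernel. Suppose $\lambda=\log(1+p/s^2)\le n/2$. Kotekal and Gao [16] found the detection radius of this set. Inserting it in Theorems 1 and 6 gives

$$R^*(n,\Theta)\asymp\frac sn+s^2\Big\{\frac\lambda n+\max_k\min\Big(\mu_k,\frac{\sqrt{k\lambda}}n\Big)\Big\}^2 .$$

**Failure of term by term rules.** Let $n=1$ and $k\ge2$. Let $\Theta$ consist of the $k\times k$ arrays with entries in $[-1,1]$ and at most one nonzero row. Take $T$ in (8) to be the largest row sum of the $Y_i^2-1$. Theorem 1 gives $R^*(1,\Theta)\le Ck\log k$.

Now let $T=\sum_if_i(Y_i)$, and let $\pi$ fill a uniformly chosen row with ones. Then

$$E_\pi T-E_0T\le\frac{\sqrt{e-1}}k\sum_i\{\operatorname{Var}_0f_i(Y_i)\}^{1/2}\le\{(e-1)\operatorname{Var}_0T\}^{1/2}.$$

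Since $Q=k$ under $\pi$, the maximum risk of $T$ is at least $k^2/16$. Rules of the type used in [7, 9] therefore cannot give Theorem 1.

## 3. Nonquadratic estimators

In this section we fix $L\ge1$ and put

$$\Delta=\Delta_n(L),\qquad A=\{i:\ 0<w_i\le2n\Delta/L\}.$$

*3.1. Selection of coordinates.* The quadratic rule $\sum_{i\in S}w_i(Y_i^2-1/n)$ has variance $2n^{-2}\sum_{i\in S}w_i^2$ at the origin and bias $-\sum_{i\notin S}w_i\theta_i^2$. For a fixed set $S$ it may be impossible to make both small. It is always possible when $S$ depends on the data.

**THEOREM 2.** *There are an absolute constant $C_*$ and a randomized rule $\hat S=\hat S(Y)\subset A$ such that*

$$\sup_{\theta\in\Theta}E_\theta\Big\{\frac L{n^2\Delta}\sum_{i\in\hat S}w_i^2+\sum_{i\notin\hat S}w_i\theta_i^2\Big\}\le C_*\Delta .\tag{9}$$

For $w_i\equiv1$ and $L=1$, the rule keeps $O(n^2\Delta_n^2)$ coordinates on average and misses energy $O(\Delta_n)$. This holds however large $\|\theta\|$ may be.

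The Bayes rule for the loss in (9) thresholds the posterior means of the $\theta_i^2$. We show that if its risk is large, then a part of the signal with large energy cannot be detected. By solidity this part lies in $\Theta$, which contradicts the definition of $\Delta$. The difficulty is that the part is chosen using the noise, whereas a prior must be independent of the noise. The next lemma removes this dependence by keeping only what survives two independent runs. We write $U_{<i}=(U_1,\ldots,U_{i-1})$.

**LEMMA 1.** *There is an absolute constant $0<c_0\le1/16$ with the following property. Let $\mu$ be a bounded random vector in $\mathbb R^d$. Let $U=\mu+z$ and $U'=\mu+z'$, where $z,z'$ are standard normal and $\mu,z,z'$ are independent. Put*

$$x_i=E\{\min(\mu_i^2,1)\mid U_{<i}\}.$$

*Let $\tau_i$ be a nonnegative integer valued function of $U_{<i}$ with $x_ie^{\tau_i}\le1$, and put $b_i=x_i^2e^{\tau_i}1\{\tau_i\ge1\}$. Let $\tau_i',b_i'$ be the same functions of $U'$, and set*

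$$\zeta_i=\min(\mu_i^2,\tau_i,\tau_i'),\qquad V=\sum_i(b_i+b_i').$$

*If $(\tilde\zeta,\tilde V)$ is an independent copy of $(\zeta,V)$, then*

$$E\Big\{e^{-V-\tilde V}\prod_i\cosh\Big(c_0\sqrt{\zeta_i\tilde\zeta_i}\Big)\Big\}\le1.\tag{10}$$

*3.2. Construction of the estimator.* Fix $0<\varepsilon\le1/2$. Generate independent standard normal sequences $z',z^{(1)},z^{(2)},\ldots$, and split the data into

$$Y^{(0)}=\sqrt\varepsilon\,Y+\sqrt{(1-\varepsilon)/n}\,z',\qquad X=\sqrt{1-\varepsilon}\,Y-\sqrt{\varepsilon/n}\,z'.$$

These are independent, and $X=\sqrt{1-\varepsilon}\,\theta+n^{-1/2}\xi$ with $\xi$ standard normal. For $j\ge1$, let $S_j$ be the result of applying $\hat S$ to $(Y^{(0)}+n^{-1/2}z^{(j)})/\sqrt2$, with fresh randomization. Replace $S_j$ by the empty set if $\sum_{i\in S_j}w_i^2>2C_*n^2\Delta^2/L$. We combine these sets by the penalized maximum of Laurent and Massart [17]:

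$$\hat Q=\frac1{1-\varepsilon}\sup_{j\ge1}\Big\{\sum_{i\in S_j}w_i\Big(X_i^2-\frac1n\Big)-(2C_*+9)\Delta-\frac{18\Delta}L\log(j+1)\Big\}.\tag{11}$$

**THEOREM 3.** *Write $\hat Q=Q(\theta)+Z+\rho$, where*

$$Z=\frac2{\sqrt{(1-\varepsilon)n}}\sum_{i\in A}w_i\theta_i\xi_i\sim N\Big(0,\frac{4\sigma^2}{1-\varepsilon}\Big),\qquad\sigma^2=\frac1n\sum_{i\in A}w_i^2\theta_i^2 .$$

*For every $u\ge0$ and every $\theta\in\ell_2$ with $Q(\theta)<\infty$,*

$$P_\theta(\rho>18u\Delta/L)\le2e^{-L-u}.\tag{12}$$

*For $\theta\in\Theta$ we also have*

$$P_\theta\{\rho<-C\Delta(1/\varepsilon+u/L)\}\le6e^{-u}\tag{13}$$

*and*

$$L\sigma^2\le2\Delta Q(\theta),\qquad\sqrt L\,\sigma\le\max\{2\Delta,\omega_n(L)\}.\tag{14}$$

*In particular, $E_\theta\rho^2\le C\Delta^2/\varepsilon^2$ on $\Theta$.*

*3.3. Efficient estimation.* For $w_i\equiv1$ the information bound at $\theta$ is $4\|\theta\|^2/n$. We can say exactly when it is attained uniformly.

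**THEOREM 4.** *Let $w_i\equiv1$ and let $\Theta$ be bounded. There are estimators $\hat Q_n$ with*

$$\limsup_{n\to\infty}\ \sup_{\theta\in\Theta}\{nE_\theta(\hat Q_n-Q(\theta))^2-4\|\theta\|^2\}\le0\tag{15}$$

*if and only if $\sqrt n\,\Delta_n\to0$.*

REMARK 1. Property (15) implies full efficiency in the sense of [7], namely maximum risk $4M^2n^{-1}(1+o(1))$. For Besov and $L_p$ balls with $p<2$ the condition reads $\alpha>1/(2p)$, the range in Theorem 2 of [7].

## 4. Adaptation

Inequality (12) holds outside $\Theta$ as well. Estimators built for different spaces can therefore be combined by taking their maximum, as was done for Besov balls in [8].

**THEOREM 5.** *Let $w_i\equiv1$ and let $\Theta_1,\Theta_2,\ldots$ be solid orthosymmetric. Let $L_k\ge1$, and suppose that $\Theta_k$ contains a point with $n\|\theta\|^2\ge L_k$. Let $D_k<\infty$ be the value of $\Delta_n(L_k)$ for $\Theta_k$. There is a single estimator such that, for all $k$ and all $\theta\in\Theta_k$,*

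$$E_\theta(\hat Q-Q(\theta))^2\le C\Big(\frac{\|\theta\|^2}n+D_k^2+\sum_je^{-L_j}D_j^2\Big).$$

*Conversely, an estimator with risk at most $e^{-L_k}D_k^2/4$ at the origin has maximum risk at least $D_k^2/4$ over $\Theta_k$.*

The cost of adaptation is thus governed by the growth of $\Delta_n(L)$ in $L$.

## 5. Testing and confidence intervals

Consider testing

$$H_0:\theta=0\qquad\text{against}\qquad H_a:\theta\in\Theta,\ Q(\theta)\ge a.$$

Let $a_n(\gamma)$ be the infimum of those $a$ for which some test has type I error plus maximal type II error at most $\gamma$. Let $\ell_n(\gamma)$ be the infimum of those $\ell$ for which some estimator satisfies $\sup_\Theta P_\theta(|\hat Q-Q(\theta)|>\ell)\le\gamma$.

**THEOREM 6.** *For $0<\gamma\le1/4$ and $L=\log(1/\gamma)$,*

$$a_n(\gamma)\asymp\Delta_n(L),\qquad\ell_n(\gamma)\asymp\Delta_n(L)+\omega_n(L).$$

The constants do not depend on $\gamma$. Cai and Low [7, Section 5] used testing to bound the estimation risk from below. Theorems 1 and 6 show that this bound is always sharp once the modulus term is added.

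REMARK 2. Let $w_i\equiv1$. Suppose that sample size $n$ suffices to test $\theta=0$ against a nonempty alternative $\|\theta\|\ge r$, with both errors at most $1/4$. The proof of Theorem 6 gives $\Delta_n\le3r^2$ and $nr^2\ge\log2$. Select $\hat S$ by Theorem 2, and estimate its coordinates from a fresh sample of size $n^2r^2$. This estimates the whole vector $\theta$ with squared error $Cr^2$, using total sample size $Cn^2r^2$. It removes the logarithmic factor and the convexity assumption from the comparison of testing and estimation in [15], at the price of a larger constant in the accuracy.

## 6. Discussion

The quantities in (3) make sense for any set containing the origin. The next result shows that (5) can fail if either hypothesis on $\Theta$ is removed.

**PROPOSITION 1.** *Let $w_i\equiv1$. The ratio $R^*(n,\Theta)/(\Delta_n^2+\omega_n^2)$ is unbounded over each of the following classes:*

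(i) *bounded, orthosymmetric, quadratically convex sets that are star-shaped about the origin;*

(ii) *compact convex sets with $\Theta=-\Theta$.*

The results have two limitations. The rule in Theorem 2 comes from a minimax argument, and no efficient algorithm is claimed for general $\Theta$. Also, outside the efficient case the risk is determined only up to absolute constants, which we have not tried to optimize.

Several ideas in the proof have precedents. Jia and Polyanskiy [15] extract a prior that is hard to detect from the analysis of soft thresholding, whereas we extract one from a Bayes rule. Following the posterior along a Brownian observation is Eldan's stochastic localization [12]. Lemma 1 is in the spirit of Borell's reverse hypercontractivity [5]. Intersecting the errors of two independent runs is also used, in learning theory, in [2].

## 7. Proofs

We first prove Lemma 1, then Theorems 2 and 3. The other theorems follow quickly from these. Lemma 1 rests on an inequality for one coordinate.

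**LEMMA 2.** *There is an absolute constant $0<c_0\le1/16$ such that the following holds. Let $\vartheta$ be a random vector and $\mu$ one of its coordinates. Let $U=\mu+z$, with $z$ standard normal and independent of $\vartheta$. For a bounded function $p=p(\vartheta,U)\ge0$ put*

$$\bar p=E(p\mid\vartheta),\qquad m=E(p^2\mid U),\qquad x=E\min(\mu^2,1).$$

*If $\tau\ge0$ is an integer with $xe^\tau\le1$, then*

$$\sum_{j\ge0}\frac{c_0^{2j}}{(2j)!}\big\{E\,\bar p^2\min(\mu^2,\tau)^j\big\}^2\le\big(1+x^2e^\tau1\{\tau\ge1\}\big)Em^2.\tag{16}$$

PROOF. By homogeneity assume $Ep^2=1$, so that $Em=1$. Define $\nu\in[0,1]$ by $\nu^2=1-E\bar p^2$, and put

$$W=Em^2-(E\bar p^2)^2\ge\operatorname{Var}(m)+\nu^2 .$$

For $\tau=0$, (16) says only that $W\ge0$. Assume $\tau\ge1$.

For $h>0$ let $G=\{|U|>h\}$ and $q=P(|z|>h)\le e^{-h^2/2}$. Write

$$P(G\mid\vartheta)=q+g(\mu),\qquad r=P(G^c\mid\vartheta).$$

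The function $g$ is even and increasing in $|\mu|$, with $g(0)=0$ and $|g''|\le1$. Thus $0\le g(\mu)\le\min(\mu^2,1)$ and $P(G)\le q+x$. For $t>0$, the conditional Cauchy–Schwarz inequality gives

$$E\{p^2(1+t1_G)\mid\vartheta\}\ge\frac{\bar p^2}{E\{(1+t1_G)^{-1}\mid\vartheta\}}=\bar p^2\,\frac{1+t}{1+tr}\ge\bar p^2\Big(1+\frac{tq}{1+t}+\frac{tg(\mu)}{1+tr}\Big).$$

The expectation of the left side is

$$1+tE(m1_G)\le1+t(q+x)+t\sqrt{W(q+x)}.$$

On the right, $(1-\nu^2)\{1+tq/(1+t)\}\ge1+tq-t^2q-2\nu^2$. Therefore

$$E\frac{\bar p^2g(\mu)}{1+tr}\le x+\sqrt{W(q+x)}+tq+\frac{2\nu^2}t .$$

Take $t=\nu e^{h^2/4}$, or let $t\downarrow0$ if $\nu=0$. Since $\nu\le\min(1,\sqrt W)$,

$$E\frac{\bar p^2g(\mu)}{1+e^{h^2/4}r}\le x+\sqrt W\big(\sqrt x+4e^{-h^2/4}\big).\tag{17}$$

Let $M_0=E\bar p^2\min(\mu^2,1)$ and $M_k=E\bar p^21\{\mu^2\ge k\}$ for $k\ge1$. We claim that

$$M_k\le C\big(x+e^{-k/16}\sqrt W\big),\qquad0\le k<\tau.\tag{18}$$

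For $h=1$ we have $g''(0)>0$, so $g(\mu)\ge c\min(\mu^2,1)$. Then (17) gives (18) for $k=0$, and also for $k<9$ because $M_k\le M_0$. For $k\ge9$ take $h=\sqrt k/2$. On $\{\mu^2\ge k\}$ we have $r\le e^{-k/8}/2$ and $g(\mu)=1-q-r\ge1/2$. Since $x\le e^{-k}$, (17) again gives (18).

Now define $F(a)=(c_0^ja^j/\sqrt{(2j)!})_{j\ge1}\in\ell_2$ for $a\ge0$. For $c_0\le1/16$,

$$\|F(a)\|^2=\cosh(c_0a)-1\le256c_0^2e^{a/16}.$$

Coordinatewise,

$$F(\min(\mu^2,\tau))\le\min(\mu^2,1)F(1)+\sum_{k=1}^{\tau-1}1\{\mu^2\ge k\}F(k+1).$$

By the triangle inequality and (18),

$$\big\|E\bar p^2F(\min(\mu^2,\tau))\big\|\le Cc_0\sum_{k=0}^{\tau-1}e^{k/32}\big(x+e^{-k/16}\sqrt W\big)\le Cc_0\big(xe^{\tau/2}+\sqrt W\big).$$

For $c_0$ small enough, the square of the right side is at most $x^2e^\tau+W$. The term $j=0$ in (16) equals $Em^2-W$, and $Em^2\ge1$. This proves (16). □

PROOF OF LEMMA 1. Put $a_i=\min(\mu_i^2,\tau_i)$. For $0\le t\le d$ and a multi-index $\alpha=(\alpha_{t+1},\ldots,\alpha_d)$, define

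$$p_{\alpha,t}=E\Big(\prod_{i>t}e^{-b_i}a_i^{\alpha_i/2}\ \Big|\ \mu,U_{\le t}\Big),\qquad m_{\alpha,t}=E(p_{\alpha,t}^2\mid U_{\le t}),$$

and

$$N_t=\sum_\alpha m_{\alpha,t}^2\prod_{i>t}\frac{c_0^{2\alpha_i}}{(2\alpha_i)!}.$$

Thus $N_d=1$. Now $b_t$ is a function of $U_{<t}$, and $a_t$ is a function of $(\mu,U_{<t})$. Hence

$$p_{(j,\alpha),t-1}=e^{-b_t}a_t^{j/2}E(p_{\alpha,t}\mid\mu,U_{<t}).$$

Apply Lemma 2 conditionally on $U_{<t}$, to the coordinate $\mu_t$ and the function $p_{\alpha,t}$. Summing over $\alpha$ gives

$$N_{t-1}\le e^{-4b_t}(1+b_t)E(N_t\mid U_{<t})\le E(N_t\mid U_{<t}).$$

It follows that $N_0\le1$.

With $a_i'=\min(\mu_i^2,\tau_i')$ we have $\zeta_i\le\sqrt{a_ia_i'}$. The two runs are independent given $\mu$, so

$$E\Big(e^{-V}\prod_i\zeta_i^{\alpha_i}\Big)\le Ep_{\alpha,0}^2=m_{\alpha,0}.$$

Expanding each hyperbolic cosine shows that the left side of (10) is at most $N_0$. □

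PROOF OF THEOREM 2. Replace $\theta$ by $\sqrt n\,\theta$ and $w_i$ by $w_iL/(n\Delta)$. We may then assume

$$n=1,\qquad\Delta_1(L)=L,\qquad A=\{i:0<w_i\le2\}.\tag{19}$$

*Step 1. Two consequences of the definition of $\Delta$.* First,

$$\sum_{i\notin A}w_i\theta_i^2\le L\qquad\text{for all }\theta\in\Theta.\tag{20}$$

Indeed, let $\theta'\in\Theta$ be the restriction of $\theta$ to $\{i:w_i>2\}$. If $\|\theta'\|^2>L$, the point mass at $\sqrt L\,\theta'/\|\theta'\|$ would give $\Delta_1(L)\ge2L$. So $\|\theta'\|^2\le L$, and the point mass at $\theta'$ gives $Q(\theta')\le L$.

Second, let $\eta$ be a random vector in a compact subset of $\Theta$, let $V\ge0$ be a random variable, and let $(\tilde\eta,\tilde V)$ be an independent copy of $(\eta,V)$. Then

$$Ee^{\langle\eta,\tilde\eta\rangle-V-\tilde V}\le1\qquad\text{implies}\qquad EQ(\eta)\le5L+4EV.\tag{21}$$

To see this, take $u'>u\ge L$ and $G=\{Q(\eta)\ge u',\ V\le u/4\}$. By (4), $\Delta_1(u)\le u$. So if $P(G)>0$, the law of $\eta$ given $G$ has $\chi_1>e^u$. The hypothesis of (21) then gives $P(G)^2e^u\le e^{u/2}$. Letting $u'\downarrow u$,

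$$P(Q(\eta)>u)\le e^{-u/4}+P(4V>u).$$

Integration over $u\ge L$ proves (21).

*Step 2. A potential function.* Fix a finite set $I\subset A$. Let $\mathcal P$ be the class of finitely supported priors on the vectors of $\Theta$ that vanish outside $I$. Steps 2 to 5 show that

$$E\sum_{i\in I}\min\{w_i^2,\ w_iE(\theta_i^2\mid Y)\}\le C_2L\qquad\text{for all }\pi\in\mathcal P,\tag{22}$$

with $C_2$ absolute.

Put $K=128$ and $\delta_i=\kappa w_i$, where the absolute constant $0<\kappa\le1/(2K)$ is chosen in Step 4. Thus $K\delta_i\le1$. Let

$$\psi(y)=1-(1+y)^{-1/4},\qquad\varphi_i(v)=w_i\delta_i\,\psi(v/\delta_i).$$

Each $\varphi_i$ is concave, vanishes at zero, and satisfies $\varphi_i(v)\asymp w_i\min(v,\delta_i)$.

Draw $\theta$ from $\pi\in\mathcal P$ and observe $X(t)=t\theta+B(t)$, where $B$ is an independent standard Brownian motion in $\mathbb R^I$. Let $\mathcal F_t$ be the filtration of $X$, and put

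$$v_i(t)=E(\theta_i^2\mid\mathcal F_t),\qquad f_\pi(t)=\sum_{i\in I}E\varphi_i(v_i(t)).$$

By Jensen's inequality each term of $f_\pi$ is nonincreasing in $t$. The main estimate is that, for an absolute constant $C_1\ge1$,

$$f_\pi(t)\le C_1L+C_1\sum_{l\ge0}2^{l/2}\{f_\pi(t)-f_\pi(t+2^{-l})\}.\tag{23}$$

The posterior $\pi_t$ at time $t$ belongs to $\mathcal P$, and $f_\pi(t+s)=Ef_{\pi_t}(s)$. It therefore suffices to prove (23) at $t=0$.

*Step 3. A part of the signal that cannot be detected.* Write $v_i=E\theta_i^2$ and ignore the coordinates with $v_i=0$. Put $i$ in the layer $I_l$ if $l$ is the least nonnegative integer with $v_i\le4^l\delta_i$. For $i\in I_l$ define

$$\bar v_i=4^l\delta_i,\qquad\beta_i=\max(2^{-l},K\delta_i),\qquad s_i=4^{-l}/\beta_i,\qquad h_i=4^{-l}w_iv_i,$$

and let $H=\sum_ih_i$. These definitions give

$$s_i\le2^{-l},\qquad Ks_i\bar v_i\le1,\qquad f_\pi(0)\le CH.$$

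For $l\ge1$ they also give $\bar v_i<4v_i$ and $\delta_i^2\le4\kappa h_i$.

Let $\mu_i=\sqrt{s_i}\,\theta_i$ and $U_i=X_i(s_i)/\sqrt{s_i}=\mu_i+z_i$. Let $U'=\mu+z'$ be a second run with independent noise. For $i\in I_l$ put

$$\hat v_i=E(\theta_i^2\mid U_j,\ j\in I_l,\ j<i)>0,\qquad\tau_i=\max\{0,\lfloor\log(K\bar v_i/\hat v_i)\rfloor\}.$$

We apply Lemma 1 to each layer separately. Its hypothesis holds, since $x_i\le\min(1,s_i\hat v_i)$ and hence $x_ie^{\tau_i}\le Ks_i\bar v_i\le1$ when $\tau_i\ge1$. Moreover $b_i\le Ks_i^2\bar v_i\hat v_i$, so

$$4^{-l}Eb_i\le\beta_i^2Ks_i^2\bar v_iv_i=K\kappa h_i.\tag{24}$$

Let $(\zeta_i)_{i\in I_l}$ and $V_l$ be the variables given by the lemma. For $l\ge1$ replace $\zeta_i$ by $\min(\zeta_i,1)$, which preserves (10). With independent random signs, set

$$\eta_i=\pm(c_0\beta_i\zeta_i/4)^{1/2},\qquad V=\sum_l4^{-l-1}V_l+K^2\kappa H .$$

All other coordinates of $\eta$ are zero. Since $\eta_i^2\le\beta_is_i\theta_i^2\le\theta_i^2$, the vector $\eta$ lies in a finite union of compact boxes contained in $\Theta$.

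Take an independent copy of the whole construction and put $y_i=c_0(\zeta_i\tilde\zeta_i)^{1/2}$. The average of $e^{\langle\eta,\tilde\eta\rangle}$ over the signs is $\prod_i\cosh(\beta_iy_i/4)$. For $l=0$ we have $\beta_i=1$, and convexity gives $\log\cosh(y_i/4)\le\frac14\log\cosh y_i$. For $l\ge1$ we have $y_i\le1$, so $\log\cosh y_i\ge y_i^2/3$ and

$$\log\cosh(\beta_iy_i/4)\le(4^{-l}+K^2\delta_i^2)\frac{y_i^2}{32}\le4^{-l-1}\log\cosh y_i+K^2\kappa h_i .$$

Since $\sum_l4^{-l-1}\le1$, Hölder's inequality and (10) yield

$$Ee^{\langle\eta,\tilde\eta\rangle-V-\tilde V}\le E\prod_l\Big(e^{-V_l-\tilde V_l}\prod_{i\in I_l}\cosh y_i\Big)^{4^{-l-1}}\le1 .$$

By (24), $EV\le2K^2\kappa H$. Hence (21) gives

$$EQ(\eta)\le5L+8K^2\kappa H.\tag{25}$$

*Step 4. This part has large energy unless the potential drops.* Fix $i\in I_l$. Let $P^*$ be the probability measure with density $\theta_i^2/v_i$ with respect to $P$, and put

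$$v_i^+=v_i(2^{-l}),\qquad\gamma_i=P^*(v_i^+>4\bar v_i)=v_i^{-1}E\big(v_i^+1\{v_i^+>4\bar v_i\}\big).$$

Consider the event $D=\{U_i^2\ge8\tau_i\}$. On $D$, either $z_i^2\ge2\tau_i$ or $\mu_i^2\ge2\tau_i$. Given the earlier observations in the layer, the probability of $D$ is therefore at most

$$e^{-\tau_i}+s_i\hat v_i\le\frac{(e+1)\hat v_i}{K\bar v_i}.$$

This bound is also valid when $\tau_i=0$. Thus $P(D)\le4v_i/(K\bar v_i)$. The event $D$ belongs to $\mathcal F_{2^{-l}}$, on which $P^*$ has density $v_i^+/v_i$. Hence

$$P^*(D)\le\gamma_i+\frac{4\bar v_i}{v_i}P(D)\le\gamma_i+\frac18 .$$

Since $z_i$ is independent of $\theta$, we have $P^*(z_i^2>8)\le1/16$. Also

$$P^*(\hat v_i<v_i/16)=v_i^{-1}E\big(\hat v_i1\{\hat v_i<v_i/16\}\big)\le1/16 .$$

Call a run good if none of these three events occurs. A good run has $\tau_i\ge1$ and $\mu_i^2\le32\tau_i$. If $l\ge1$, it also has $\tau_i\le\lfloor\log(64K)\rfloor=9$. So $\zeta_i\ge\mu_i^2/288$ whenever both runs are good.

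Under $P^*$ the two runs are still independent and identically distributed given $\theta$. By Jensen's inequality, both are good with $P^*$-probability at least $(3/4-\gamma_i)_+^2\ge1/2-2\gamma_i$. Since $w_i\beta_is_iv_i=h_i$, we obtain

$$w_iE\eta_i^2\ge c_1h_i(1-4\gamma_i),\qquad c_1=c_0/2304 .$$

Choose $\kappa=c_1/(16K^2)$. Summing over $i$ and using (25),

$$H\le10L/c_1+8\sum_ih_i\gamma_i.\tag{26}$$

It remains to bound $h_i\gamma_i$. Put $y=v_i/\delta_i\le4^l$ and $y^+=v_i^+/\delta_i$. The quantity

$$\psi(y)+\psi'(y)(y^+-y)-\psi(y^+)=\int_y^{y^+}\{\psi'(y)-\psi'(u)\}\,du$$

is always nonnegative. When $y^+>4^{l+1}$ it is at least

$$\tfrac12y^+\{\psi'(4^l)-\psi'(2\cdot4^l)\}\ge c\,4^{-5l/4}y^+ .$$

Because $Ey^+=y$, it follows that

$$\varphi_i(v_i)-E\varphi_i(v_i^+)\ge c\,4^{-5l/4}w_iv_i\gamma_i=c\,2^{-l/2}h_i\gamma_i .$$

The terms of $f_\pi$ outside $I_l$ are also nonincreasing. Therefore

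$$\sum_{i\in I_l}h_i\gamma_i\le C2^{l/2}\{f_\pi(0)-f_\pi(2^{-l})\}.$$

Together with (26), this proves (23).

*Step 5. Integration and rescaling.* Let $T=32C_1$ and $\mathcal M=\sup_{\pi\in\mathcal P}f_\pi(T)$. This is finite because $I$ is finite and $\psi\le1$.

For $\lambda\ge1$, observing $\theta$ until time $T/\lambda$ is equivalent to observing $\theta/\sqrt\lambda$ until time $T$. The law of $\theta/\sqrt\lambda$ is in $\mathcal P$, and $\varphi_i(\lambda v)\le\lambda\varphi_i(v)$. Hence

$$f_\pi(T/\lambda)\le\lambda\mathcal M.\tag{27}$$

Since $f_\pi$ is nonnegative and nonincreasing,

$$\int_{T/2}^T\{f_\pi(t)-f_\pi(t+s)\}\,dt\le sf_\pi(T/2).$$

Average (23) over $[T/2,T]$, and use $\sum_l2^{-l/2}\le4$ and (27). The result is

$$f_\pi(T)\le C_1L+\frac{8C_1}Tf_\pi(T/2)\le C_1L+\frac{\mathcal M}2 .$$

Thus $\mathcal M\le2C_1L$, and (27) gives $f_\pi(1)\le2TC_1L$. Since $\min(w_i^2,w_iv)\le C\varphi_i(v)/\kappa$, this proves (22).

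*Step 6. From Bayes rules to a single rule.* Consider families $u=(u_i)_{i\in A}$ of measurable functions of $Y$ with values in $[0,1]$. They form a convex set, compact in the product of the weak-star topologies of $L^\infty(P_0)$. For finite $I\subset A$ and $\theta\in\Theta$, put

$$r_I(u,\theta)=\sum_{i\in I}E_\theta\{w_i^2u_i+w_i\theta_i^2(1-u_i)\}.$$

This is affine and continuous in $u$, since $P_\theta\ll P_0$.

Fix a finite set $\Theta_0\subset\Theta$. Restricting the coordinates to $I$ maps any prior on $\Theta_0$ to a prior in $\mathcal P$. By (22), the rule $u_i=1\{E(\theta_i^2\mid Y_j,\ j\in I)>w_i\}$ has average risk at most $C_2L$. The minimax theorem for a finite parameter set now gives a rule $u$ with $r_I(u,\theta)\le C_2L$ for all $\theta\in\Theta_0$.

Since $r_I$ increases with $I$, the closed sets $\{u:r_I(u,\theta)\le C_2L\}$ have the finite intersection property. Take $u$ in their intersection, and include $i$ in $\hat S$ with probability $u_i(Y)$. Monotone convergence and (20) give (9) with $C_*=C_2+1$. □

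PROOF OF THEOREM 3. We keep the normalization (19) and use two known inequalities. The first is Lemma 1 of [17]. For square summable $a_i\ge0$ and $y>0$, each of the events

$$\pm\sum_ia_i(\xi_i^2-1)>2\|a\|_2\sqrt y+2\|a\|_\infty y$$

has probability at most $e^{-y}$. The second is a case of reverse hypercontractivity [5]. If $z,z'$ are independent standard normal sequences, $h\ge0$ is bounded and $\bar h(z)=E\{h((z+z')/\sqrt2)\mid z\}$, then

$$\{E\bar h(z)^{-1/2}\}^{-2}\ge\{Eh(z)^{1/4}\}^4.\tag{28}$$

Both are free of dimension and extend to infinite sequences by martingale convergence.

Put $N=2C_*L$, $\mu=\sqrt{1-\varepsilon}\,\theta$ and $q_j=\sum_{i\notin S_j}w_i\mu_i^2$. Expanding the squares in (11) gives

$$(1-\varepsilon)\rho=\sup_j\{\rho_j-N-9L-18\log(j+1)\},$$

where

$$\rho_j=-q_j-2\sum_{i\in A\setminus S_j}w_i\mu_i\xi_i+\sum_{i\in S_j}w_i(\xi_i^2-1).$$

Condition on $Y^{(0)}$ and on all randomization used to form the $S_j$. These are independent of $\xi$. The linear term in $\rho_j$ is then normal with variance at most $8q_j$. Moreover $4\sqrt{q_jy}\le q_j+4y$ and $2\sqrt{Ny}+4y\le N+5y$. So, conditionally,

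$$P(\rho_j>N+9y)\le2e^{-y},\qquad P(\rho_j<-2q_j-N-9y)\le2e^{-y}.\tag{29}$$

Taking $y=L+2\log(j+1)+u$ in the first bound and summing over $j$ proves (12).

Now let $\theta\in\Theta$. Each application of $\hat S$ is to an observation from (1) with mean $\sqrt{\varepsilon/2}\,\theta\in\Theta$. Call it successful if its output $S$ satisfies

$$\sum_{i\in S}w_i^2+\frac\varepsilon2\sum_{i\notin S}w_i\theta_i^2\le N .$$

By (9) and Markov's inequality, this has probability at least $1/2$. Let $p$ be the probability of success given $Y^{(0)}$. Apply (28) with $h$ the probability of success as a function of the input noise. Since $Eh^{1/4}\ge Eh\ge1/2$, we get $Ep^{-1/2}\le4$.

Given $Y^{(0)}$, the index $J$ of the first success is geometric with mean $1/p$. Hence $EJ^{1/2}\le4$ and $P(\log J>2u)\le4e^{-u}$. Also $q_J\le2N/\varepsilon$. The second bound in (29), with $j=J$ and $y=u$, now proves (13).

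The first inequality in (14) follows from the definition of $A$. For the second, suppose that $\sqrt L\,\sigma>2L$, and let $t=\sqrt L/\sigma<1/2$. Set $\theta_i'=(1-tw_i)\theta_i$ for $i\in A$ and $\theta_i'=\theta_i$ otherwise. Then $\theta'\in\Theta$ and $\|\theta-\theta'\|^2=L$, so

$$\omega_1(L)\ge Q(\theta)-Q(\theta')\ge t\sigma^2=\sqrt L\,\sigma .$$

The bound on $E_\theta\rho^2$ follows by integrating (12) and (13). □

PROOF OF THEOREM 1. Inequality (7) gives $\Delta_n\le(1+\sqrt e)R^*(n,\Theta)^{1/2}$. The same argument applies to two points with $n\|\theta-\theta'\|^2\le1$, with $P_{\theta'}$ in place of $P_0$ and $T-Q(\theta')$ in place of $T$. It gives the same bound for $\omega_n$. Using $\sqrt Q$ in place of $Q$ in (7) gives the lower bound in (6).

For the upper bounds take $L=1$ and $\varepsilon=1/2$ in Theorem 3. Then

$$E_\theta(\hat Q-Q(\theta))^2\le16\sigma^2+C\Delta_n^2\le C(\omega_n^2+\Delta_n^2).$$

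For $\hat N=\max(\hat Q,0)^{1/2}$ we have

$$\big|\hat N-\sqrt{Q(\theta)}\big|\le|\rho|^{1/2}+|Z|/\sqrt{Q(\theta)},$$

where the last term is absent if $Q(\theta)=0$. By the first inequality in (14), the right side has second moment at most $C\Delta_n$. □

PROOF OF THEOREM 4. Suppose $\sqrt n\,\Delta_n\to0$. Take $L=1$ and $\varepsilon=(\sqrt n\,\Delta_n)^{1/2}$ in Theorem 3. For large $n$,

$$\{nE_\theta(\hat Q-Q(\theta))^2\}^{1/2}\le2\|\theta\|/\sqrt{1-\varepsilon}+C\varepsilon .$$

Since $\Theta$ is bounded, (15) follows.

Conversely, suppose that the supremum in (15) is at most $\varepsilon_n^2$, where $\varepsilon_n\to0$. Let $\pi$ be a prior on $\Theta$ with $\chi_n(\pi)\le e$, and put $q=E_\pi Q(\theta)$. By (7),

$$q\le\frac{3\varepsilon_n}{\sqrt n}+2\sqrt{\frac qn}\le\frac{3\varepsilon_n}{\sqrt n}+\frac q2+\frac2n .$$

Hence $\sqrt n\,\Delta_n\le6\varepsilon_n+4/\sqrt n\to0$. □

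PROOF OF THEOREM 5. A point mass shows that $D_k\ge L_k/n$, so for each $k$ the set $A$ contains all coordinates. Construct (11) for each pair $(\Theta_k,L_k)$, using $\varepsilon=1/2$ and the same $X$, and let $\hat Q$ be the supremum of these estimators. They share the linear term $Z$. Writing $\rho^{(j)}$ for their remainders,

$$\hat Q-Q(\theta)=Z+\sup_j\rho^{(j)},\qquad\Big(\sup_j\rho^{(j)}\Big)^2\le(\rho^{(k)})^2+\sum_j(\rho^{(j)})_+^2 .$$

By (12), $E_\theta(\rho^{(j)})_+^2\le Ce^{-L_j}D_j^2$ for every $\theta\in\ell_2$. For $\theta\in\Theta_k$ we have $E_\theta(\rho^{(k)})^2\le CD_k^2$. Since $EZ^2=8\|\theta\|^2/n$, the upper bound follows. The converse is immediate from (7). □

PROOF OF THEOREM 6. Suppose that a test between $P$ and $P'$ has error sum at most $\gamma'\le1/2$. Its variance under $P$ is at most $\gamma'(1-\gamma')$. With $\chi=E_P(dP'/dP)^2$, the Cauchy–Schwarz inequality gives

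$$(1-\gamma')^2\le(\chi-1)\gamma'(1-\gamma'),$$

that is, $\chi\ge1/\gamma'$. Since $1/(2\gamma)>e^{L/3}$, we obtain from (4)

$$a_n(\gamma)\ge a_n(2\gamma)\ge\Delta_n(L/3)\ge\Delta_n(L)/3 .$$

An interval of half-length $\ell$ and coverage $1-\gamma$ separates hypotheses whose values of $Q$ differ by more than $2\ell$, with error sum at most $2\gamma$. Thus $2\ell_n(\gamma)\ge\max\{\Delta_n(L/3),\omega_n(L/3)\}$, and (4) completes the lower bounds.

For the upper bounds use Theorem 3 with $\varepsilon=1/2$ and $u=L+5$. For each $\theta\in\Theta$, with probability at least $1-\gamma/2$,

$$|\hat Q-Q(\theta)|\le C\Delta_n(L)+C\sqrt L\,\sigma .$$

The second inequality in (14) gives the bound on $\ell_n(\gamma)$. By the first, the right side is at most $C_3\Delta_n(L)+Q(\theta)/2$ for an absolute constant $C_3$. The test that rejects when $\hat Q>C_3\Delta_n(L)$ therefore shows that $a_n(\gamma)\le4C_3\Delta_n(L)$. □

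PROOF OF PROPOSITION 1. (i) Let $\Theta=\{\theta:\sum_{i\ge2}\theta_i^2\le\theta_1^2\le1\}$. Inequality (8) with $T=2(Y_1^2-1/n)$ gives $\Delta_n\le C/n$, and boundedness gives $\omega_n\le C/\sqrt n$.

Compare the point $(1,0,0,\ldots)$ with the prior that has $\theta_1=1$ and independent symmetric entries $\pm d^{-1/2}$ in the next $d$ coordinates. The values of $Q$ are $1$ and $2$. The likelihood ratio has second moment $\cosh(n/d)^d$, which tends to $1$ as $d\to\infty$. Hence $R^*(n,\Theta)\ge1/4$ for every $n$.

(ii) Let $n=1$ and $r\to\infty$, and put $k=\lceil r^{3/2}\rceil$ and $N=\lceil e^{3r}\rceil$. Draw $a_1,\ldots,a_{2N}$ independently and uniformly from $\{\pm\sqrt{r/k}\}^k$. With $e_j$ the unit vectors of $\mathbb R^N$, define points of $\mathbb R^k\times\mathbb R^N$ by

$$\theta^{(j)}=(a_j,\sqrt r\,e_j)\quad(j\le N),\qquad\theta^{(j)}=(a_j,0)\quad(j>N).$$

Let $\Theta$ be the convex hull of the points $\pm\theta^{(j)}$. By Hoeffding's inequality, with probability at least $1-4N^2e^{-8r}\to1$,

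$$|\langle a_j,a_{j'}\rangle|\le4r^{3/4}\qquad\text{for all }j\ne j'.\tag{30}$$

Let $\Lambda_j=dP_{\theta^{(j)}}/dP_0$, and regard both the $a_j$ and $Y\sim P_0$ as random. Given the first $k$ coordinates of $Y$, the $\Lambda_j$ are independent with a common mean. Also $E\Lambda_j^2\le e^{2r}$. Therefore

$$E\Big(\frac1N\sum_{j\le N}\Lambda_j-\frac1N\sum_{j>N}\Lambda_j\Big)^2\le\frac{2e^{2r}}N\to0 .$$

We can thus fix the $a_j$ so that (30) holds and the two uniform mixtures have total variation distance tending to zero. Under these mixtures $Q$ equals $2r$ and $r$. Hence $R^*(1,\Theta)\ge(1/4-o(1))r^2$.

Every $\theta=(a,b)\in\Theta$ has the form $\sum_j\lambda_j\theta^{(j)}$ with $\sum_j|\lambda_j|\le1$. By (30),

$$\|a\|^2\ge r\sum_j\lambda_j^2-4r^{3/4}\ge\|b\|^2-4r^{3/4}.$$

So (8) applies with $T=2\sum_{i\le k}(Y_i^2-1)+4r^{3/4}$ and gives $\Delta_1^2\le Cr^{3/2}$. Finally $\omega_1^2\le8r$, and the ratio in the proposition is at least $c\sqrt r$. □
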